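# ON EULER PRODUCTS WITH A FUNCTIONAL EQUATION: DEGREES ABOVE TWO

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

The familiar Dirichlet series that have both an Euler product and a functional equation of Riemann's type all have integer degree, and the degree conjecture predicts that there are no exceptions. It has been proved for degrees below 2. We shall see that, granted a weak form of Cramér's conjecture on gaps between primes, it stops being true exactly there.

Write $\overline{f}(s)=\overline{f(\overline s)}$. Let $\mathcal E$ be the class of Dirichlet series $F(s)=\sum a_n n^{-s}$ with the following properties:

(1) Continuation: $(s-1)^mF(s)$ is entire of finite order for some integer $m\ge 0$.

(2) Ramanujan bound in mean square: $\sum_{n\le x}|a_n|^2\ll_\epsilon x^{1+\epsilon}$ for every $\epsilon>0$.

(3) Functional equation: $\gamma(s)F(s)=\omega\,\overline\gamma(1-s)\overline F(1-s)$, where
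$$\gamma(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j),\qquad |\omega|=1,\quad Q>0,\quad \lambda_j>0,\quad \Re\mu_j\ge0 .$$

(4) Euler product: $\log F(s)=\sum b_nn^{-s}$, where $b_n$ is supported on prime powers and $b_n\ll n^{\vartheta}$ for some $\vartheta<1/2$.

The degree of $F$ is $d=2\sum\lambda_j$, and $\mathcal E(d)$ denotes the set of members of degree $d$. The problem is to decide for which $d$ this set is non-empty.

**Remarks**

(1) Replacing (2) by $a_n\ll n^\epsilon$ gives Selberg's class [16]. Dropping (4), and asking in place of (2) only for absolute convergence in $\sigma>1$, gives the extended Selberg class [8]. Thus $\mathcal E$ lies between the two.

(2) The extended class has no members with $0<d<1$ (Richert [14], Conrey and Ghosh [4]; see [8]), and none with $1<d<2$ (Kaczorowski and Perelli [10]). We know of no published result that decides any non-integer degree above 2.

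(3) Booker [3] introduced positive $L$-data, a framework based on the explicit formula in which the pointwise Ramanujan bound is not assumed. By his work and that of Oliver [12], their only degrees below 2 are 0 and 1.

We need some information about primes in short intervals. For $0<\theta<1$, consider the statement

**Hypothesis $H(\theta)$.** *There is a $c<1$ such that, for all large $x$,*
$$\pi(x+x^\theta)-\pi(x)\ge x^\theta\exp\bigl(-(\log x)^c\bigr).$$

It holds for every $\theta$ if $p_{n+1}-p_n\ll\exp((\log p_n)^{c'})$ for some $c'<1$. This is far weaker than Cramér's conjecture [5] that $p_{n+1}-p_n\ll\log^2p_n$. Baker, Harman and Pintz [1] proved $H(21/40)$.

In this paper we prove that $H(\theta)$ implies that $\mathcal E(d)$ is uncountable for every real $d>2/(1-\theta)$ (Theorem 4.1). Hence, under the gap bound above, the set of degrees of $\mathcal E$ is exactly
$$\{0,1\}\cup[2,\infty),$$
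and the same is true of positive $L$-data (Section 5).

The result falls short of a determination of the degrees in Selberg's own class in two respects. For $2<d\le 80/19$ it is conditional. Also, we do not prove the pointwise Ramanujan bound. We obtain $a_n\ll n^{1/(2d)+\epsilon}$, and $|a_p|\le1$ for all but $O(x^{1/d+\epsilon})$ primes $p\le x$, where $\epsilon>0$ is fixed in advance.

**2. Definitions.** Until the end of Section 4 we assume $H(\theta)$, with $0<c<1$, and fix $\lambda_j,\mu_j$ with $d>2/(1-\theta)$. Implied constants may depend on these data and on the parameters below. They do not depend on $\omega$ or on $Q\ge1$.

**Parameters:** Choose $\varphi$ with $\theta<\varphi<1-2/d$. Fix $\alpha$ with $1/d<\alpha<2/d$. Since $d(1-\varphi)>2$, we can choose $\alpha_1,\alpha_2$ with
$$\frac1d<\alpha_1<\alpha<\alpha_2<\frac2d,\qquad \alpha+\alpha_1<d(1-\varphi)\alpha_1. \tag{2.1}$$
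Put $\sigma_0=(1+\alpha)/2$ and $\sigma_i=(1+\alpha_i)/2$ for $i=1,2$. Then $1/2<\sigma_1<\sigma_0<\sigma_2<1$.

Fix $\kappa$ with $c<\kappa<1$, and for $x\ge1$ let
$$w(x)=\exp\bigl((\log x)^\kappa\bigr).$$
Note that $w(xy)\le w(x)w(y)$.

**Cells:** The letter $M$ always denotes a power of 2. Let $X_0>2$ be a large fixed power of 2. For $M=2^k\ge X_0$, divide $[M,2M)$ into half-open *cells* $I$ of length $2^{\lceil k\varphi\rceil}$. Divide each cell into half-open *subcells* $J$ of length $2^{\lceil k\theta\rceil+1}$. All endpoints are integers. By $H(\theta)$, the number $\pi(J)$ of primes in a subcell $J\subset[M,2M)$ satisfies
$$\pi(J)\gg |J|\exp\bigl(-(\log 2M)^c\bigr). \tag{2.2}$$

**Norms:** We regard a function $u$ as the measure $u\,dx$. For a complex measure $\nu$ on $(0,\infty)$ write $\nu[n]=|\nu|([n,n+1))$. We use three Banach spaces.

The space $\mathcal M$ consists of the locally finite complex measures that have a density $\nu(x)$ on $(0,1)$ and for which
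$$\|\nu\|_{\mathcal M}^2=\int_0^1|\nu(x)|^2x^{-\alpha_2}dx+\sum_{n\ge1}\nu[n]^2n^{-\alpha}<\infty .$$
The space $\mathcal L$ consists of the functions with
$$\|u\|_{\mathcal L}^2=\int_0^1|u|^2x^{-\alpha_2}dx+\int_1^\infty|u|^2x^{-\alpha_1}dx<\infty .$$
The space $\mathcal G$ consists of the functions that vanish on $(0,X_0)$, are constant on each cell, and satisfy
$$\|g\|_{\mathcal G}^2=\int_{X_0}^\infty|g|^2x^{-\alpha}w(x)^2(\log x)^2dx<\infty .$$

**Averaging:** Let $P\nu$ be the function equal to $\nu(I)/|I|$ on each cell $I$ and to 0 on $(0,X_0)$. Each weight above varies by a bounded factor on a cell. So by Cauchy's inequality the inclusion $\mathcal L\to\mathcal M$ and the maps $P:\mathcal M\to\mathcal M$ and $P:\mathcal L\to\mathcal G$ are bounded.

Let $\mathcal M_0$ be the closed subspace of $\mathcal M$ on which $\nu(I)=0$ for every cell $I$. Then $1-P$ maps $\mathcal M$ into $\mathcal M_0$.

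**Transforms:** We write $\widehat\nu(s)=\int x^{-s}d\nu(x)$ and
$$\chi(s)=\omega\,\overline\gamma(1-s)/\gamma(s).$$
The function $\chi$ is regular in $\sigma<1$, and $\chi(s)\overline\chi(1-s)=1$. By Stirling's formula,
$$|\chi(\sigma+it)|\ll Q^{-\beta}(1+|t|)^{-d\beta/2}\qquad\Bigl(\sigma=\frac{1+\beta}2,\quad \alpha_1\le\beta\le\alpha_2\Bigr). \tag{2.3}$$

The two lemmas of this section concern $\mathcal M_0$.

**Lemma 2.1.** *Let $h\in\mathcal M_0$. The integral $\widehat h(s)$ converges absolutely for $\sigma_0<\sigma<\sigma_2$. It continues analytically to the strip $\varphi+\sigma_0-1<\sigma<\sigma_2$, which contains the line $\sigma=1-\sigma_2$, and is $O(1+|s|)$ on closed substrips. Moreover, uniformly for $\alpha_1\le\beta\le\alpha_2$,*
$$\int_{-\infty}^\infty\Bigl|\widehat h\Bigl(\frac{1-\beta}2+it\Bigr)\Bigr|^2\frac{dt}{(1+|t|)^{d\beta}}\ll\|h\|_{\mathcal M}^2. \tag{2.4}$$

*Proof.* We may suppose that $\|h\|_{\mathcal M}=1$. Absolute convergence follows from Cauchy's inequality. Let $h_*$ and $h_M$ be the restrictions of $h$ to $(0,1)$ and $[M,2M)$. Then
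$$\sum_{M\le n<2M}h[n]^2\ll M^\alpha .$$
The transform $\widehat h_*$ is regular in $\sigma<\sigma_2$ and bounded on closed substrips. It satisfies (2.4) by Plancherel's theorem.

For $M\ge X_0$ put $H(x)=h([M,x])$. Since $h$ has mass zero on each cell, for $x\in I$ we have
$$|H(x)|^2\le|I|\sum_{n\in I}h[n]^2 .$$
Therefore
$$\int_M^{2M}|H|^2dx\ll M^{2\varphi+\alpha},\qquad \widehat h_M(s)=s\int_M^{2M}H(x)x^{-s-1}dx. \tag{2.5}$$
It follows that $\widehat h_M(s)\ll|s|M^{\varphi+\sigma_0-1-\sigma}$, and summing over $M$ gives the continuation. The strip contains $\sigma=1-\sigma_2$ because $(\alpha+\alpha_2)/2<2/d<1-\varphi$.

Now let $\sigma=(1-\beta)/2$, and for $T\ge1$ put
$$S_M(T)=\int_{-T}^T|\widehat h_M(\sigma+it)|^2dt .$$
As in Gallagher [6], majorize the indicator function of $[-T,T]$ by a Fejér kernel whose Fourier transform is $O(T)$ and is supported in $[-1/T,1/T]$. On expanding the square we get
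$$S_M(T)\ll M^{-2\sigma}\,T\sum_{\substack{M\le n,n'<2M\\ |n-n'|\ll 1+M/T}}h[n]h[n']\ll M^{\alpha+\beta}\Bigl(1+\frac TM\Bigr). \tag{2.6}$$
For $M\ge X_0$, (2.5) and Plancherel's theorem also give
$$S_M(T)\ll T^2M^{-2\sigma-1}M^{2\varphi+\alpha}=M^{\alpha+\beta}(T/T_0)^2,\qquad T_0=M^{1-\varphi}. \tag{2.7}$$

We sum $T^{-d\beta}S_M(T)$ over dyadic $T$, using (2.7) for $T\le T_0$ and (2.6) for $T>T_0$. Since $1<d\alpha_1\le d\beta\le d\alpha_2<2$ and $T_0\le M$, both ranges are dominated by $T\asymp T_0$. So the integral in (2.4), with $h_M$ in place of $h$, is
$$\ll M^{\alpha+\beta-d(1-\varphi)\beta}\le M^{\alpha+\alpha_1-d(1-\varphi)\alpha_1}.$$
The last exponent is negative by (2.1). The finitely many $M<X_0$ contribute $O(1)$ by (2.6). Minkowski's inequality now gives (2.4).

**Lemma 2.2.** *There is a conjugate-linear map $R:\mathcal M_0\to\mathcal L$, of norm $O(Q^{-\alpha_1})$, such that*
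$$\widehat{Rh}(s)=\chi(s)\,\overline{\widehat h}(1-s)\qquad(\sigma_1<\sigma<\sigma_2).$$

*Proof.* Call the right side $G(s)$. It is regular in $\sigma_1\le\sigma\le\sigma_2$. By (2.3) and (2.4), throughout this strip
$$\int|G(\sigma+it)|^2dt\ll Q^{-2\alpha_1}\|h\|_{\mathcal M}^2 .$$
By the Paley–Wiener theorem for a strip [13, Ch. I], there is a unique function $u$ with $\widehat u=G$ in the open strip, and
$$2\pi\int_0^\infty|u|^2x^{1-2\sigma}dx=\int|G(\sigma+it)|^2dt\qquad(\sigma_1\le\sigma\le\sigma_2).$$
Take $Rh=u$, and apply this formula with $\sigma=\sigma_1$ and $\sigma=\sigma_2$.

**3. Multiplicative functions with prescribed averages.** Given $g\in\mathcal G$ and $z\in\mathbf C$, define a completely multiplicative function $a_n$ by
$$a_2=z,\qquad a_p=0\quad(2<p<X_0),\qquad a_p=\frac1{\pi(J)}\int_Jg\,dx\quad(p\in J).$$
Put
$$A(g,z)=\sum_{n\ge1}a_n\delta_n,\qquad N(g,z)=\sum_{n\text{ composite}}a_n\delta_n .$$
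The primes in a cell $I$ have total mass $\int_Ig\,dx$, so
$$PA(g,z)=g+PN(g,z). \tag{3.1}$$
We show that the last term is of second order.

**Lemma 3.1.** *There are constants $\rho_0>0$ and $C$ such that, whenever $\rho=\|g\|_{\mathcal G}+|z|\le\rho_0$, we have $|a_p|\le p^{\alpha/2}$ for all $p$ and*
$$\|A(g,z)-\delta_1\|_{\mathcal M}\le C\rho,\qquad\|PN(g,z)\|_{\mathcal G}\le C\rho^2 .$$

*Proof.* We begin with two global bounds. Since $\sum_{p\in J}|a_p|\le\int_J|g|\,dx$, Cauchy's inequality gives
$$\sum_p|a_p|p^{-\sigma_0}w(p)\ll|z|+\|g\|_{\mathcal G}\Bigl(\int_{X_0}^\infty\frac{dx}{x\log^2x}\Bigr)^{1/2}\ll\rho .$$
As $w$ is submultiplicative, for small $\rho$ we deduce that
$$\sum_{m\ge2}|a_m|m^{-\sigma_0}w(m)\ll\rho. \tag{3.2}$$

Next let $\eta=\varphi-\theta$ and $\Delta=(\eta/3)^\kappa+(1-\eta/3)^\kappa$. Then $\Delta>1$, so we can fix $0<\tau<1$ with $(1-\tau)\Delta>1$. Let $W$ be the completely multiplicative function with $W(p)=w(p)^{1-\tau}$. Thus $W(n)\ge w(n)^{1-\tau}\ge1$.

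By (2.2), for $J\subset[M,2M)$,
$$\sum_{p\in J}|a_p|^2\le\frac{|J|}{\pi(J)}\int_J|g|^2dx\ll w(M)^{2\tau}\int_J|g|^2dx,$$
because $c<\kappa$. Hence $\sum_p|a_p|^2p^{-\alpha}W(p)^2\ll\rho^2$. The corresponding sum over integers with exactly $k$ prime factors is at most the $k$th power of this one. So for small $\rho$,
$$\sum_{n\ge2}|a_n|^2n^{-\alpha}W(n)^2\ll\rho^2,\qquad\sum_{n\text{ composite}}|a_n|^2n^{-\alpha}W(n)^2\ll\rho^4. \tag{3.3}$$
This proves everything except the bound for $PN$.

Write each composite $n$ as $mp$, where $p$ is its largest prime factor. Let $N_1$ be the part of $N$ with $m\le p^\eta$, and let $N_2$ be the rest.

If $n$ occurs in $N_2$, then $n=n_1n_2$ with $n_1,n_2\ge n^{\eta/3}$. Indeed, if $p\ge n^{1/3}$ we take $n_1=p$ and $n_2=m$. Otherwise all prime factors are below $n^{1/3}$, and $n$ has a divisor between $n^{1/3}$ and $n^{2/3}$. By the concavity of $u^\kappa$,
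$$W(n)\ge\bigl(w(n_1)w(n_2)\bigr)^{1-\tau}\ge w(n)^{(1-\tau)\Delta}\gg w(n)\log n .$$
A cell $I$ contains exactly $|I|$ integers. So Cauchy's inequality on each cell, together with (3.3), gives
$$\|PN_2\|_{\mathcal G}^2\ll\sum_{n\text{ in }N_2}|a_n|^2n^{-\alpha}w(n)^2(\log n)^2\ll\rho^4 .$$

For $N_1$ we have the pointwise bound
$$|PN_1|\le\sum_{m\ge2}|a_m|\,P\nu_m,\qquad \nu_m=\sum_{p\ge m^{1/\eta}}|a_p|\delta_{mp}.$$
The prime 2 does not occur in $\nu_m$. Fix $m$, and consider only the cells $I$ with $\nu_m(I)\ne0$. If such a cell lies in $[M,2M)$, then $m\le(2M)^\eta$. The interval $I/m$ therefore has length
$$|I|/m\gg M^{\varphi-\eta}=M^\theta,$$
while every subcell that meets it has length $O(M^\theta)$.

Let $I^*$ be the union of the subcells that meet $I/m$. Then $|I^*|\ll|I|/m$. Since the intervals $I/m$ are disjoint, each subcell lies in $O(1)$ of the sets $I^*$. Also
$$\frac{\nu_m(I)^2}{|I|}\le\frac1{|I|}\Bigl(\int_{I^*}|g|\,dy\Bigr)^2\ll\frac1m\int_{I^*}|g|^2dy .$$
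For $x\in I$ and $y\in I^*$ we have $x\asymp my$ and $m\ll y$. Hence
$$x^{-\alpha}w(x)^2(\log x)^2\ll m^{-\alpha}w(m)^2\cdot y^{-\alpha}w(y)^2(\log y)^2 .$$
Summing over $I$, we obtain
$$\|P\nu_m\|_{\mathcal G}\ll m^{-\sigma_0}w(m)\|g\|_{\mathcal G}.$$
By (3.2), $\|PN_1\|_{\mathcal G}\ll\rho^2$. This proves the lemma.

**Lemma 3.2.** *If $\|g\|_{\mathcal G}$, $\|g'\|_{\mathcal G}$ and $|z|$ are at most $\varepsilon$, where $\varepsilon\le\rho_0/3$, then*
$$\|A(g,z)-A(g',z)\|_{\mathcal M}\le3C\|g-g'\|_{\mathcal G},$$
$$\|PN(g,z)-PN(g',z)\|_{\mathcal G}\le9C\varepsilon\|g-g'\|_{\mathcal G}.$$

*Proof.* Suppose $g\neq g'$, and put $g_\zeta=g+\zeta(g'-g)$. If the complex number $\zeta$ is within $\varepsilon/\|g-g'\|_{\mathcal G}$ of the segment $[0,1]$, then $\|g_\zeta\|_{\mathcal G}+|z|\le3\varepsilon$.

The restrictions of $A(g_\zeta,z)-\delta_1$ and $PN(g_\zeta,z)$ to $(0,M)$ are polynomials in $\zeta$ with values in finite-dimensional spaces. By Lemma 3.1 their norms are at most $3C\varepsilon$ and $9C\varepsilon^2$ for these $\zeta$. Apply Cauchy's estimate to their derivatives, integrate over $[0,1]$, and let $M\to\infty$.

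**4. Existence of functions with degree above two.** We can now prove the main result.

**Theorem 4.1.** *Assume $H(\theta)$. Let $\lambda_j>0$ and $\Re\mu_j\ge0$ be given, with*
$$d=2\sum\lambda_j>\frac2{1-\theta},$$
*and let $1/d<\alpha<2/d$. There are $\varepsilon>0$ and $Q_0$ with the following property. For every $Q\ge Q_0$, $|\omega|=1$ and $|z|\le\varepsilon$, there is an Euler product*
$$F(s)=\prod_p\Bigl(1-\frac{a_p}{p^s}\Bigr)^{-1}=\sum_{n=1}^\infty\frac{a_n}{n^s},\qquad a_2=z,\qquad\sum_{n=1}^\infty\frac{|a_n|^2}{n^\alpha}<\infty,$$
*which is entire, belongs to $\mathcal E(d)$, and satisfies the functional equation with the data $Q,\omega,\lambda_j,\mu_j$.*

*Proof.* We look for $g\in\mathcal G$ and $h\in\mathcal M_0$ such that, as measures,
$$A(g,z)=h+Rh. \tag{4.1}$$
For this it is enough that $(g,h)$ be a fixed point of the map $(g,h)\mapsto(g^*,h^*)$, where
$$g^*=PRh-PN(g,z),\qquad h^*=(1-P)\bigl(A(g,z)-Rh\bigr).$$
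Indeed, at a fixed point (3.1) gives $P(A-Rh)=0$, and then $h=A-Rh$.

Let $K\ge1$ bound the norms of $P:\mathcal L\to\mathcal G$, of $1-P:\mathcal M\to\mathcal M$, and of $1-P:\mathcal L\to\mathcal M$. Take $\varepsilon\le\rho_0/3$ small in terms of $K$ and $C$. By Lemma 2.2 we can then take $Q_0$ so large that $R$ has norm at most $\varepsilon^2$ for $Q\ge Q_0$.

Consider the complete metric space
$$B=\{(g,h)\in\mathcal G\times\mathcal M_0:\ \|g\|_{\mathcal G}\le\varepsilon,\ \|h\|_{\mathcal M}\le3K\},$$
with distance $\|g-g'\|_{\mathcal G}+\varepsilon\|h-h'\|_{\mathcal M}$. For $(g,h)\in B$, Lemma 3.1 gives
$$\|g^*\|_{\mathcal G}\le3K^2\varepsilon^2+4C\varepsilon^2\le\varepsilon,\qquad\|h^*\|_{\mathcal M}\le K(1+2C\varepsilon)+3K^2\varepsilon^2\le3K .$$
So $B$ is mapped into itself. For two points of $B$, Lemma 3.2 gives
$$\|g^*-g'^*\|_{\mathcal G}\le9C\varepsilon\|g-g'\|_{\mathcal G}+K\varepsilon^2\|h-h'\|_{\mathcal M},$$
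$$\varepsilon\|h^*-h'^*\|_{\mathcal M}\le3KC\varepsilon\|g-g'\|_{\mathcal G}+K\varepsilon^3\|h-h'\|_{\mathcal M}.$$
Thus distances are multiplied by $O(\varepsilon)$. The map is a contraction, and (4.1) has a solution.

Let $a_n$ be the coefficients of $A(g,z)$ for this solution. By Lemma 3.1, $\sum|a_n|^2n^{-\alpha}<\infty$. So $F$ converges absolutely for $\sigma>\sigma_0$, and property (2) holds. Property (4) holds with $\vartheta=\alpha/2<1/2$, since $b_{p^k}=a_p^k/k$ and $|a_p|\le p^{\alpha/2}$.

For $\sigma_0<\sigma<\sigma_2$ the transforms of all three terms in (4.1) converge absolutely, and we obtain
$$F(s)=\widehat h(s)+\chi(s)\,\overline{\widehat h}(1-s). \tag{4.2}$$
By Lemma 2.1 the right side is regular in $1-\sigma_2<\sigma<\sigma_2$, with polynomial growth on closed substrips. This continues $F$ to $\sigma>1-\sigma_2$. Since $\chi(s)\overline\chi(1-s)=1$, formula (4.2) shows that
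$$F(s)=\chi(s)\overline F(1-s)$$
in the strip. This is property (3).

The right side of the last equation is regular in $\sigma<\sigma_2$, so $F$ is entire. It is bounded for $\sigma\ge1$ and has polynomial growth for $0\le\sigma\le1$. For $\sigma\le0$ it is $O(\exp(|s|^2))$ by Stirling's formula. Hence $F$ has finite order, and the proof is complete.

We remark that the exponent $1/d$ is best possible. Kaczorowski and Perelli [9] showed that in the extended Selberg class the abscissa of absolute convergence is at least $(d+1)/(2d)$. By Cauchy's inequality, $\sum|a_n|^2n^{-\alpha}$ must then diverge when $\alpha<1/d$.

Some earlier work is close to ours in spirit. Hecke [7] found that his functional equation of degree 2 has infinitely many independent solutions when the conductor exceeds 4. Kulikov, Nazarov and Sodin [11] showed that sufficiently dense nodes always carry Fourier summation formulas. The nodes $n^{1/d}$ satisfy their density condition when $d>2$, and Lemma 2.2 rests on the same principle. Neither construction gives multiplicative coefficients.

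Spreading a prescribed density over the primes in short intervals is a device from the theory of Helson zeta-functions; see Seip [15] and Bochkov and Romanov [2]. No functional equation is imposed there. The additional step here is Lemma 3.1, which controls the composite numbers with no loss of a power of $x$. This is what allows $d$ to approach 2.

**5. Consequences.** In the first two corollaries we assume that
$$p_{n+1}-p_n\ll\exp\bigl((\log p_n)^{c'}\bigr)\quad\text{for some }c'<1. \tag{5.1}$$
Then $H(\theta)$ holds for every $\theta$, with any $c$ between $c'$ and 1.

**Corollary 5.1.** *Assume (5.1). Then $\mathcal E(d)$ is non-empty if and only if $d\in\{0,1\}\cup[2,\infty)$. For $d>2$ it contains a continuum of functions with one and the same functional equation.*

*Proof.* The ranges $0<d<1$ and $1<d<2$ are excluded by the results quoted in Remark (2). The functions $1$, $\zeta$ and $\zeta^2$ have degrees 0, 1 and 2.

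For $d>2$ choose $0<\theta<1-2/d$, and apply Theorem 4.1 with $\gamma(s)=Q^s\Gamma(ds/2)$. Different values of $z$ give different functions.

**Corollary 5.2.** *Assume (5.1). The set of degrees of positive $L$-data, in the sense of [3], is $\{0,1\}\cup[2,\infty)$.*

*Proof.* By [3, Theorem 1.7] and [12, Theorem 1.2], a positive $L$-datum of degree less than 2 has degree 0 or 1. The degrees 0, 1 and 2 occur as before.

For $d>2$ take $F$ from Theorem 4.1. The function $\Lambda=\gamma F$ is regular in $\sigma>0$, and so is entire by the functional equation. It has finite order, and its zeros lie in $1-\sigma_0\le\sigma\le\sigma_0$. For $n\ge2$ put $f(n)=b_nn^{-1/2}\log n$, and put
$$K(x)=\sum_j\frac{e^{-(1/2+\mu_j/\lambda_j)x}}{1-e^{-x/\lambda_j}},\qquad m(\xi)=\operatorname{ord}_{s=1/2+i\xi}\Lambda(s)\ge0 .$$
Since $\alpha<1$, we have
$$f(n)\ll n^{(\alpha-1)/2}\log n,\qquad\sum_{n\ge2}|f(n)|^2<\infty .$$
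This gives Booker's axiom (A1). Axioms (A2) and (A3) are immediate, and (A4) is the explicit formula for $\Lambda$, with $f(1)$ its real constant term. The datum is positive, and its degree is $2\lim_{x\to0^+}xK(x)=d$.

Finally, the contrapositive of Corollary 5.1 is unconditional. It shows what would be needed to extend the theorem of [10] to any degree above 2.

**Corollary 5.3.** *Suppose that $\mathcal E(d)$ is empty for a single $d>2$. Then, for every $c<1$, there are infinitely many $n$ with*
$$p_{n+1}-p_n>\exp\bigl((\log p_n)^c\bigr).$$
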